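\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fd{\mathfrak d}
\def\fg{\mathfrak g}
\def\fj{\mathfrak j}
\def\fk{\mathfrak k}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fs{\mathfrak s}
\def\ft{\mathfrak t}
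\def\fu{\mathfrak u}

\begin{document}

\title[Transversely homogeneous foliations]
{Linear representations of quasiprojective groups,\\ $1$-motives and\\ transversely homogeneous foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a structure theorem for all linear representations of fundamental groups of quasiprojective manifolds, with no hypothesis on the rank, on the Zariski closure of the image, or on the monodromy at infinity. If the Zariski closure has dimension $d$, then a generically finite cover fibers over a base of dimension at most $32d^3$ in such a way that, on a very general fiber, the representation is built from characters, Shimura varieties and $1$-motives. In particular its unipotent radical has class at most two there. We deduce a structure theorem for transversely homogeneous foliations with regular singularities, in every codimension.
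\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a complex linear algebraic group and $H\subset G$ an algebraic subgroup. A flat algebraic principal $G$-bundle $P$ over a quasiprojective manifold $X$ defines a horizontal foliation $\mathcal H$ on $P/H$. We call it a {\bf Riccati foliation} over $X$ with fiber $G/H$. A singular foliation $\mathcal F$ on a projective manifold is {\bf transversely homogeneous}, with model $G/H$, if on a dense Zariski open subset $X$ it has the form $s^*\mathcal H$ for an algebraic section $s$ of $P/H$ transverse to $\mathcal H$. Transversely affine, projective and conformal foliations of any codimension are of this kind. The structure has \emph{regular singularities} when the connection on $P$ has.

For $G/H=\mathbb P^1$, Loray, Pereira and Touzet \cite{LPT} showed that such foliations have only three sources: Riccati foliations over curves, polydisk Shimura modular orbifolds, and closed $1$-forms. In the regular singular case this reflects a classification of rank two representations of quasiprojective groups, due to Corlette and Simpson \cite{CS} and completed in \cite{LPT}.

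Our aim is to extend this classification to every linear algebraic group. Curves are replaced by varieties whose dimension is bounded in terms of the group, polydisks by Hermitian symmetric domains, and closed $1$-forms by characters and $1$-motives. It turns out that nothing else is needed.

\subsection{Representations of quasiprojective fundamental groups}
From now on $X$ is a connected complex quasiprojective manifold. A {\bf virtual fibration} of $X$ is a pair of morphisms of quasiprojective manifolds
\[
X\xleftarrow{\ \pi\ }X'\xrightarrow{\ f\ }Z,
\]
where $\pi$ is dominant and generically finite, and $f$ is a $C^\infty$ locally trivial fibration with connected fibers.

The \emph{monodromy algebra} $\fg$ of a representation $\rho:\pi_1(X)\to\GL_n(\C)$ is the Lie algebra of the Zariski closure of its image. The monodromy algebra of the restriction of $\rho$ to a fiber of $f$ is an ideal $\fg_f\subset\fg$. We say that $\rho$ is {\bf $e$-primitive} if $\fg_f=\fg$ for every virtual fibration with $\dim Z\le e$. Equivalently, no positive dimensional quotient of the algebraic monodromy group comes, after a generically finite cover, from a variety of dimension at most $e$ (Lemma \ref{L:descent}).

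Consider the following three kinds of local systems on $X$.
\begin{enumerate}
\item[(a)] \emph{Characters}, that is, local systems of rank one.
\item[(b)] \emph{Pull-backs of tautological local systems.} Let $\mathbf S$ be a semisimple $\Q$-group whose symmetric space $\mathcal D$ is Hermitian, and let $\Gamma\subset\mathbf S(\Q)\cap\mathbf S(\R)^+$ be a torsion free arithmetic subgroup. We call $\mathfrak H=\Gamma\backslash\mathcal D$ a Shimura variety. Each algebraic representation of $\mathbf S_\C$ defines a tautological local system on $\mathfrak H$, which can be pulled back by any morphism $X\to\mathfrak H$.
\item[(c)] \emph{Variations of $1$-motives}, that is, local systems underlying an admissible graded polarizable variation of mixed $\Z$-Hodge structure with Hodge types among $(0,0)$, $(-1,0)$, $(0,-1)$, $(-1,-1)$. By \cite[\S10.1]{HodgeIII}, each fiber is the Hodge realization of a $1$-motive, which is a semiabelian variety with finitely many marked points.
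\end{enumerate}
A representation is {\bf modular} if, after pull-back by a dominant generically finite morphism, it is a subquotient of a direct sum of tensor products of local systems of these three kinds and of their duals.

\begin{THM}\label{THM:A}
Let $X$ be a quasiprojective manifold and $\rho:\pi_1(X)\to\GL_n(\C)$ a representation whose monodromy algebra has dimension $d$. If $\rho$ is $32d^2$-primitive, then it is modular.
\end{THM}

Iterating this alternative gives a description of an arbitrary representation.

\begin{COR}\label{COR:B}
Let $X$ be a quasiprojective manifold and $\rho:\pi_1(X)\to\GL_n(\C)$ any representation. Let $d$ be the dimension of its monodromy algebra. There is a virtual fibration $f:X'\to Z$ with $\dim Z\le 32d^3$ such that the restriction of $\rho$ to a very general fiber of $f$ is modular.
\end{COR}

The bounds do not depend on $X$. By contrast, the Shimura varieties and the $1$-motives which occur have unbounded dimension for fixed $d$, see Section \ref{S:examples}.

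The closest earlier results concern the two extreme cases. When the Zariski closure is simple and $\rho$ is not rigid or not integral, $\rho$ virtually factors through a variety of dimension at most the rank of the group. This is due to Zuo \cite{Zuo}, Katzarkov \cite{Katzarkov} and Jost--Zuo \cite{JZ}, and it is our starting point. It says nothing about rigid integral representations, which were described in rank two in \cite{CS} and, on projective manifolds, in rank three in \cite{LS}. At the other extreme, solvable quotients which are not virtually nilpotent are related to fibrations over curves by the work of Arapura \cite{Arapura}, Campana \cite{Campana} and Delzant \cite{Delzant}. Nilpotency class two has appeared under strong geometric hypotheses on $X$: in the work of Rogov \cite{Rogov} when a higher Albanese map is dominant, and in that of Cao, Deng, Hacon and P\u aun \cite{CDHP} when $X$ is special in the sense of Campana.

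Our method is to put a mixed Hodge structure on a Lie algebra $\fm$, of uncontrolled dimension, which surjects onto $\fg$. The kernel is usually not compatible with the Hodge structure, so we degenerate it to a graded ideal of the same codimension. If the resulting quotient has a Hodge type $(p,q)$ with $p\le-2$, then Griffiths transversality prevents its period map from being dominant, and an argument of Ax--Schanuel type produces a fibration. The dimension of the base depends only on the codimension of the ideal.

\subsection{Monodromy groups}
Theorem \ref{THM:A} leaves very few possibilities for a monodromy group which does not come in part from small dimension.

\begin{COR}\label{COR:C}
Under the hypotheses of Theorem \ref{THM:A}, we have $\fg=\ft\oplus(\fs\ltimes\fu)$, where $\ft$ is the Lie algebra of a central torus, $\fs$ is semisimple, and $\fu$ is the Lie algebra of the unipotent radical. Moreover:
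\begin{enumerate}
\item $[\fu,\fu]$ is central in $\fg$;
\item $\fs$ has no factor of type $G_2$, $F_4$ or $E_8$;
\item every nontrivial irreducible $\fs$-submodule of $\fu$ is a tensor product of minuscule representations of classical simple factors.
\end{enumerate}
\end{COR}

Item (1) can be seen as a Castelnuovo--de Franchis theorem for iterated integrals of length at least three. Item (3) gives an analogue, for quasiprojective groups, of the vanishing theorems of Raghunathan and Margulis for lattices. Suppose that $\rho$ is Zariski dense in a simple group $S$, and that $H^1(X,W)\ne0$ for an irreducible $S$-module $W$ which is neither trivial nor minuscule, for instance the adjoint module. A nonzero class defines a Zariski dense representation in $S\ltimes W$, and every proper ideal of $\fs\ltimes W$ lies in $W$. Hence $\rho$ virtually factors through a variety of dimension at most $32(\dim S+\dim W)^2$.

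\begin{remark}
If $\fg$ has no simple factor of type $D_m$ $(m\ge4)$, $E_6$ or $E_7$, the Shimura varieties produced by the proof are of abelian type \cite[\S2.3]{DeligneShimura}. Their tautological local systems then come from abelian schemes, so characters and $1$-motives suffice in Corollary \ref{COR:B}.
\end{remark}

\subsection{Transversely homogeneous foliations}
Corollary \ref{COR:B} extends the trichotomy of \cite{LPT} to every codimension and every model.

\begin{THM}\label{THM:D}
Let $\mathcal F$ be a transversely homogeneous foliation on a projective manifold, with model $G/H$ and regular singularities. There is a virtual fibration $X\xleftarrow{\pi}X'\xrightarrow{f}Z$, with $\dim Z\le 32(\dim G)^3$ and very general fiber $F$, for which one of the following holds.
\begin{enumerate}
\item The foliation $\pi^*\mathcal F$ is the pull-back of a Riccati foliation over $Z$ with fiber $G/H$.
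\item The monodromy on $F$ is infinite and virtually nilpotent of class at most two. The developing map on $F$ is an algebraic expression in exponentials of primitives of closed algebraic $1$-forms, and in iterated integrals of algebraic $1$-forms of length at most two.
\item A generically finite cover of $F$ has a nonconstant morphism to a Shimura variety, and the monodromy on $F$ is built from its tautological local systems, from characters and from a variation of $1$-motives.
\end{enumerate}
\end{THM}

In case (1), the general leaf is covered by algebraic subvarieties of codimension at most $\dim Z$ in that leaf.

In two respects these results are weaker than those known in rank two. We do not treat irregular singularities, which are covered in \cite{LPT}. Also, our constants are far from optimal: for $G=\SL_2(\C)$ the base can be taken to be a curve.

\subsection{Structure of the paper}
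Section \ref{S:virtual} collects the formal properties of virtual fibrations and recalls what is known for semisimple groups. Section \ref{S:fibration} produces fibrations from variations of mixed Hodge structure. Section \ref{S:factor} applies this to representations and disposes of the torus part of the monodromy group. Theorem \ref{THM:A} and its corollaries are proved in Section \ref{S:structure}, and Theorem \ref{THM:D} in Section \ref{S:foliations}. Section \ref{S:examples} contains examples.

\section{Virtual fibrations}\label{S:virtual}

\subsection{Descent and composition}
A dominant morphism of quasiprojective manifolds induces a map of fundamental groups whose image has finite index. It therefore does not change monodromy algebras. A dominant rational map $X\dashrightarrow Z$ gives a virtual fibration after Stein factorization and restriction to Zariski open subsets. The image of the fundamental group of a fiber is normal in $\pi_1(X')$, which is why $\fg_f$ is an ideal.

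Primitivity is inherited by quotient representations and by pull-backs under dominant generically finite morphisms. We shall therefore pass freely to finite \'etale covers, and in particular assume that Zariski closures are connected.

\begin{lemma}\label{L:descent}
Let $\rho:\pi_1(X)\to G$ be Zariski dense in a connected group, let $f$ be a virtual fibration, and let $G_f$ be the connected normal subgroup with Lie algebra $\fg_f$. After replacing $X'$ and $Z$ by generically finite covers, the representation $\pi_1(X')\to G/G_f$ factors through $\pi_1(Z)$.
\end{lemma}
\begin{proof}
The fundamental group of a fiber has finite image in $G/G_f$. By Selberg's lemma, there is a finite \'etale cover of $X'$ whose fundamental group has torsion free image. After Stein factorization the fibers have trivial image, and the homotopy sequence of the fibration concludes.
\end{proof}

\begin{lemma}\label{L:compose}
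Let $f:X'\to Z$ be a virtual fibration of $X$ and $F$ a very general fiber. For every virtual fibration $g:Y\to B$ of $F$, there is a virtual fibration of $X$, with base of dimension $\dim Z+\dim B$, which has a fiber in common with $g$.
\end{lemma}
\begin{proof}
Let $k\subset\C$ be a countable algebraically closed field of definition of $f$, and take $F=f^{-1}(z)$ with $z$ generic over $k$. The morphisms $Y\to F$ and $g$ are defined over a finitely generated extension of $k(z)$. They spread out to morphisms $\mathcal Y\to X'\times_ZT$ and $\mathcal Y\to\mathcal B$ over a $k$-variety $T$ which is smooth over $Z$, and we recover them at a point $t\in T$ generic over $k$.

After shrinking $T$ and $\mathcal B$ over $k$, the morphism $\mathcal B\to T$ is smooth and $\mathcal Y\to\mathcal B$ has a relative normal crossing compactification. The latter is then a locally trivial fibration. Restrict it over a smooth subvariety of $T$ which passes through $t$ and is \'etale over $Z$.
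\end{proof}

\subsection{Semisimple groups}
The next theorem is proved in \cite{Zuo,Katzarkov} for projective manifolds and in \cite{JZ} for quasiprojective ones. See \cite{CDY} for a recent account of the harmonic maps and reduction morphisms involved.

\begin{thm}[Zuo, Katzarkov, Jost--Zuo]\label{T:JZ}
Let $S$ be an absolutely almost simple group over a $p$-adic field $K$, and let $\rho:\pi_1(X)\to S(K)$ be Zariski dense and unbounded. There is a virtual fibration with $\dim Z\le\rank S$ on whose fibers $\rho$ has finite image.
\end{thm}

\begin{cor}\label{C:rigid}
Let $S$ be a connected semisimple group and let $\rho:\pi_1(X)\to S(\C)$ be Zariski dense and $(\rank S)$-primitive. Then:
\begin{enumerate}
\item $\rho$ is rigid, and is conjugate to a representation defined over a number field and bounded at every finite place;
\item the local system attached to any algebraic representation of $S$ is a direct summand of the complexification of a polarizable variation of $\Z$-Hodge structure.
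\end{enumerate}
\end{cor}
\begin{proof}
It suffices to prove (1) for the simple factors of the adjoint group, so assume $S$ simple and adjoint. Let $\rho_\eta$ be the generic point, over $\overline\Q$, of an irreducible component of $\Hom(\pi_1(X),S)$ containing $\rho$. It is Zariski dense, and $\ker\rho_\eta\subset\ker\rho$.

Suppose that some trace of $\mathrm{Ad}\circ\rho_\eta$ is not an algebraic integer. A finitely generated field of definition of $\rho_\eta$ then embeds in a $p$-adic field in such a way that this trace has absolute value greater than one. Theorem \ref{T:JZ} gives a fibration on whose fibers $\rho_\eta$, and hence $\rho$, has finite image. This contradicts primitivity. So the traces are constant algebraic integers on every component through $\rho$, which proves (1).

All Galois conjugates of $\rho$ are rigid. By Mochizuki \cite[Chapter 10]{Mochizuki} they underlie polarized complex variations of Hodge structure. Together with integrality this gives (2), by the argument of \cite[Theorem 5]{Simpson}, which does not use compactness.
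\end{proof}

\section{Existence of fibrations}\label{S:fibration}

\subsection{The monodromy algebra of a variation}\label{SS:MHS}
A \emph{variation} will mean an admissible graded polarizable variation of mixed $\Q$-Hodge structure. Fix $x\in X$. Let $\mathbf H$ be the Tannaka group of graded polarizable mixed $\Q$-Hodge structures. It is connected. Let $\Pi$ be the Tannaka group, at $x$, of the $\Q$-local systems whose simple subquotients are summands of pure variations. We use the following result \cite[Theorem 1.1 and Corollary 1.2]{DE}, which is close to Hain's theory of relative completions \cite{Hain}.

\begin{thm}[D'Addezio--Esnault]\label{T:DE}
Every representation of $\Pi$ embeds in the local system underlying a variation. The Tannaka group of the category of variations on $X$ is $\Pi\rtimes\mathbf H$. The projection to $\mathbf H$ corresponds to constant variations, and the splitting is given by the fiber at $x$.
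\end{thm}

For the rest of this section $\mathbb V$ is a variation whose algebraic monodromy group $M$ is connected and has unipotent radical, meaning that $M_\C$ has no nontrivial character. Put $\fm=\Lie M_\C$. The group $\mathbf H$ acts on $M$, so $\fm$ carries a rational mixed Hodge structure compatible with the bracket. We have $W_0\fm=\fm$. By Deligne's semisimplicity theorem, $W_{-1}\fm$ is the radical.

Let $\fm=\bigoplus\fm^{p,q}$ be Deligne's bigrading. We call $p$ the \emph{degree}, and write $\fm^p$ and $\fm^{\le p}$ for the corresponding sums of components. The word \emph{graded} refers to the degree. Thus $F^k\fm=\bigoplus_{p\ge k}\fm^p$. For a bigraded subspace $\fn$ put
\[
\fb(\fn)=\bigoplus_{\min(p,q)\le-2}\fn^{p,q}.
\]
Recall that $\overline{\fm^{p,q}}\subset\fm^{q,p}+\bigoplus_{r<q,\,s<p}\fm^{r,s}$. Hence, for a mixed Hodge substructure $\fn$,
\begin{equation}\label{E:bad}
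\fb(\fn)=\fn^{\le-2}+\overline{\fn^{\le-2}}\ \supset\ W_{-3}\fn .
\end{equation}

\begin{lemma}\label{L:conj}
Transport the Deligne bigrading of $\mathbb V_y$ to $\mathbb V_x$ along a path. The result is conjugate under $M(\C)$ to the Deligne bigrading of $\mathbb V_x$.
\end{lemma}
\begin{proof}
Deligne's bigrading is compatible with tensor products. It defines a homomorphism $h:\mathbb G_m^2\to\mathbf H_\C$. At the point $y$ it defines a homomorphism $h_y:\mathbb G_m^2\to(M\rtimes\mathbf H)_\C$ lifting $h$, that is, a section of $M_\C\rtimes_h\mathbb G_m^2\to\mathbb G_m^2$. This section depends continuously on the point $y$ of the universal cover. Homomorphisms from a torus are rigid, so all the $h_y$ are conjugate under $M_\C\rtimes_h\mathbb G_m^2$. The second factor centralizes $h_x$, so they are conjugate under $M(\C)$.
\end{proof}

Ideals of $\fm$ are invariant under $M(\C)$. Consequently, statements about ideals and bigradings do not depend on the base point. For instance, let $f$ be a virtual fibration. The ideal $\fm_f$ is a rational mixed Hodge substructure when the base point lies on the fiber, and therefore for every base point. The corresponding normal subgroup of $M$ again has unipotent radical.

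\subsection{Graded ideals}
Give the bundle $\mathcal V=\mathbb V\otimes\mathcal O_X$ its algebraic structure with regular singularities \cite{Deligne}. Its Hodge filtration is then algebraic \cite{Kashiwara}. Let $P\to X$ be the flat algebraic principal $M_\C$-bundle of frames $\mathcal V_x\to\mathcal V_y$ which respect the flat tensors. Its connection form $\omega$ takes values in $\fm$ and satisfies $d\omega+\frac12[\omega,\omega]=0$.

Let $Q\subset P$ be the subvariety of frames which respect the Hodge filtration. By Lemma \ref{L:conj} it maps onto $X$. It is a principal bundle under a subgroup with Lie algebra $F^0\fm$. Griffiths transversality says that
\begin{equation}\label{E:Griffiths}
\omega(TQ)\subset F^{-1}\fm .
\end{equation}

\begin{lemma}\label{L:subalgebra}
Let $Q'\subset Q$ be a smooth irreducible locally closed subvariety which dominates $X$. If $\omega|_{Q'}$ takes values in a Lie subalgebra $\fa\subset\fm$, then $\fa=\fm$. In particular $F^{-1}\fm$ generates $\fm$ as a Lie algebra.
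\end{lemma}
\begin{proof}
The pull-back of $P$ to $Q'$ has a tautological section, in which the connection form is $\omega|_{Q'}$. Its monodromy therefore lies in the connected analytic subgroup with Lie algebra $\fa$. Since $Q'$ dominates $X$, this subgroup is Zariski dense in $M_\C$.

By Chevalley's theorem on algebraic hulls, $\fa\supset[\fm,\fm]$. The abelianization of $M_\C$ is a vector group, in which every complex Lie subalgebra is algebraic. Hence $\fa=\fm$. For the last assertion, take for $Q'$ a component of $Q$ and use \eqref{E:Griffiths}.
\end{proof}

The following criterion is a relative of the Ax--Schanuel theorem for variations of Hodge structure \cite{BT,Chiu,GK}. We give a direct proof, following the method of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

\begin{prop}\label{P:graded}
Let $\fj\subset\fm$ be a graded ideal. There is a virtual fibration $f:X'\to Z$ such that
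\[
\dim Z\le\dim\fm/\fj\qquad\text{and}\qquad\fm_f\subset F^{-1}\fm+\fj .
\]
\end{prop}
\begin{proof}
Let $\Omega$ be the reduction of $\omega|_Q$ modulo $\fj$. By equivariance its rank is constant along the fibers of $Q$. After shrinking $X$, the rank is constant on $Q$. The Maurer--Cartan equation shows that $\ker\Omega$ is a foliation, and that $\Omega$ is invariant under the flows of local vector fields tangent to it.

This foliation projects onto an algebraic foliation $\mathcal K$ of $X$. A vector is tangent to $\mathcal K$ if and only if $\omega$ sends its lifts to $Q$ into $F^0\fm+\fj$. In particular $\mathcal K$ has codimension at most $\dim\fm/\fj$.

\emph{First case: $\mathcal K$ has a Zariski dense leaf.} Let $L$ be a leaf of $\ker\Omega$ above it, and let $Q'$ be the smooth locus of the Zariski closure of $L$. Then $Q'$ is irreducible, dominates $X$, is invariant under $\ker\Omega$, and contains $L$.

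The local flows tangent to $\ker\Omega$ preserve both $Q'$ and $\Omega$. So the subspace $\fa=\Omega(T_yQ')$ of $\fm/\fj$ is the same for all $y\in L$. As $L$ is Zariski dense in $Q'$, the form $\Omega|_{Q'}$ takes values in $\fa$ everywhere, and so does its differential. The Maurer--Cartan equation at a point of $L$ now gives $[\fa,\fa]\subset\fa$. Applying Lemma \ref{L:subalgebra} to the preimage of $\fa$, we get $\fa=\fm/\fj$. By \eqref{E:Griffiths}, $\fm=F^{-1}\fm+\fj$, and we take for $Z$ a point.

\emph{General case.} Let $f$ be the virtual fibration defined by the field of rational first integrals of $\mathcal K$. Then $\dim Z\le\dim\fm/\fj$, and a very general fiber $F$ contains a Zariski dense leaf \cite{Bonnet}. Put the base point on $F$. Since $\fm_f$ and $\fj$ are graded,
\[
\fm_f\cap(F^0\fm+\fj)=F^0\fm_f+(\fj\cap\fm_f).
\]
Hence $\mathcal K|_F$ is the foliation attached to the variation $\mathbb V|_F$ and the ideal $\fj\cap\fm_f$. The first case, applied on a finite cover of $F$ with connected monodromy group, gives $\fm_f=F^{-1}\fm_f+(\fj\cap\fm_f)$.
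\end{proof}

\subsection{Arbitrary ideals}
We now drop all compatibility between the ideal and the Hodge structure.

\begin{thm}\label{T:fibration}
Let $\fk\subset\fm$ be any complex ideal of codimension at most $d$. There is a virtual fibration $f:X'\to Z$ with $\dim Z\le2d^2$ such that $\fb(\fm_f)\subset\fk$.
\end{thm}
\begin{proof}
Let $\fg^{\le p}$ be the image of $\fm^{\le p}$ in $\fg=\fm/\fk$. Let $\fj^p$ be the projection of $\fk\cap\fm^{\le p}$ to $\fm^p$. Then $\fj=\bigoplus\fj^p$ is a graded ideal, and
\[
\fm^p/\fj^p\simeq\fg^{\le p}/\fg^{\le p-1}.
\]
In particular $\fj$ has the same codimension as $\fk$.

Suppose that $\fg^{\le-2}\ne0$. We claim that $\fg^{\le-3}\ne\fg^{\le-2}$. Otherwise $\fm^{-2}\subset\fj$, so $F^{-1}\fm+\fj$ is a subalgebra. By Lemma \ref{L:subalgebra} it equals $\fm$. Then $\fm^p=\fj^p$ for all $p\le-2$, and $\fg^{\le-2}=0$. This proves the claim.

Proposition \ref{P:graded} gives a virtual fibration, with base of dimension at most $d$, such that $\fm_f^{-2}\subset\fj^{-2}$. The image of $\fm_f^{\le-2}$ in $\fg$ is then contained in $\fg^{\le-3}$. It is thus strictly smaller than the image of $\fm^{\le-2}$.

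Repeat the construction on a very general fiber, with the ideal $\fk\cap\fm_f$ of $\fm_f$, and compose the fibrations by Lemma \ref{L:compose}. After at most $d$ steps we reach a virtual fibration with base of dimension at most $d^2$ and $\fm_f^{\le-2}\subset\fk$.

Now do the same on the fibers with the complex conjugate ideal $\overline\fk$. This only makes $\fm_f$ smaller. We obtain $\fm_f^{\le-2}\subset\fk\cap\overline\fk$ with a base of dimension at most $2d^2$, and \eqref{E:bad} concludes.
\end{proof}

\section{Factorization of representations}\label{S:factor}

\subsection{Hodge envelopes}\label{SS:envelope}
Let us say that a representation $\rho$ is \emph{of Hodge origin} if its Zariski closure $G$ is connected with unipotent radical, and the induced representation in the semisimple quotient of $G$ satisfies conclusion (2) of Corollary \ref{C:rigid}. We do not ask that $\rho$ itself underlie a variation, or be defined over a number field.

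Extension groups of local systems commute with extension of scalars. So such a $\rho$ factors through a surjection $\Pi_\C\to G$. Let $M$ be the smallest quotient of $\Pi$ which is defined over $\Q$, inherits the action of $\mathbf H$, and through which $\rho$ factors. We call it the \emph{Hodge envelope} of $\rho$. By Theorem \ref{T:DE}, it is the algebraic monodromy group of a variation. We pass to a finite cover to make it connected.

Write $\fg=\fm/\fk$. A \emph{twist} of $\fk$ is its image under an element of the group generated by $\Aut(\C)$ and $\mathbf H(\C)$. It is again a complex ideal of codimension $\dim\fg$.

\begin{lemma}\label{L:envelope}
The Hodge envelope has the following properties.
\begin{enumerate}
\item The twists of $\fk$ have zero intersection.
\item The radical of $M$ is unipotent.
\item The monodromy preserves a lattice in every rational representation of $M$.
\item If $\rho$ is $e$-primitive, then $\fm_f+\fk'=\fm$ for every twist $\fk'$ and every virtual fibration with $\dim Z\le e$.
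\end{enumerate}
\end{lemma}
\begin{proof}
The intersection of the twists of $\ker(M_\C\to G)$ is defined over $\Q$ and stable under $\mathbf H$. It is trivial by minimality, which gives (1). The radical of $M_\C$ has unipotent image in the quotient by each twist, which gives (2).

Since $\mathbf H$ is connected, it preserves each simple factor of $\mathrm{Gr}^W_0\fm$. By (1), each of these factors is therefore a Galois conjugate of a simple factor of $\fg$. Hence the monodromy in the semisimple quotient of $M$ is bounded at every prime. Being finitely generated, it preserves a lattice in each simple subquotient of a rational representation. Choose a vector space splitting of a composition series, and rescale these lattices so as to clear the denominators of finitely many generators and of their inverses. This proves (3).

Finally, (4) holds for $\fk$ by definition. It holds for the twists because $\fm_f$ is stable under $\Aut(\C)$ and $\mathbf H(\C)$.
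\end{proof}

\begin{cor}\label{C:twostep}
Let $\rho$ be of Hodge origin with $\dim\fg\le d$. There is a virtual fibration with $\dim Z\le2d^2$ such that the radical of $\fg_f$ is nilpotent of class at most two.
\end{cor}
\begin{proof}
The radical of $\fg_f$ is the image of $W_{-1}\fm_f$. By Theorem \ref{T:fibration} and \eqref{E:bad}, we can arrange that $W_{-3}\fm_f\subset\fk$.
\end{proof}

\subsection{Tori}
A general representation has a torus in its radical, to which Hodge theory does not apply. We move the relevant character to a torsion point, and replace it there by a unipotent deformation of finite order.

\begin{prop}\label{P:torus}
Let $\rho$ be $32d^2$-primitive, where $d=\dim\fg$. After a finite \'etale cover, $\rho=\rho_1\cdot\tau$, where $\tau$ takes values in a central torus of the Zariski closure, and $\rho_1$ is $32d^2$-primitive and of Hodge origin.
\end{prop}
\begin{proof}
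Write the connected Zariski closure as $G=(S\cdot T)\ltimes U$, with $S$ semisimple, $T$ a torus commuting with $S$, and $U$ unipotent. Put $G_1=S\ltimes U$. On a finite cover, the image of $\pi_1(X)$ in $G/G_1$ is a free abelian group. It then lifts along the isogeny $T\to G/G_1$ to a Zariski dense homomorphism $\tau:\pi_1(X)\to T$.

Modulo $U$ we can write $\rho=\rho_S\cdot\tau$, where $\rho_S$ is Zariski dense in $S$ and $32d^2$-primitive. Corollary \ref{C:rigid} applies to $\rho_S$. If $T$ centralizes $U$, then $\rho_1=\rho\cdot\tau^{-1}$ is a Zariski dense representation in $G_1$ and we are done.

Suppose it does not. Then $U/[U,U]$ has an irreducible quotient on which $T$ acts nontrivially. As a local system this quotient is $W\otimes\chi$, where $W$ is an irreducible $S$-module and $\chi$ is a character of infinite order. Since $\rho$ is Zariski dense, $H^1(X,W\otimes\chi)\neq0$.

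\emph{Step 1: moving $\chi$ to a torsion point.} Consider the closed subset
\[
\Sigma=\{\chi'\in\Hom(\pi_1(X),\C^*)\ :\ H^1(X,W\otimes\chi')\ne0\}.
\]
An automorphism $\sigma$ of $\C$ transports regular singular connections on $X$ to regular singular connections on the conjugate variety ${}^\sigma X$. This preserves tensor products, dimensions of cohomology groups, algebraic monodromy groups and primitivity. By Corollary \ref{C:rigid}, the transport of $W$ is a local system defined over $\overline\Q$. So for every $\sigma$ the transport of $\Sigma$ is closed and defined over $\overline\Q$.

Such sets are called absolute $\overline\Q$-closed. A theorem of Budur and Wang \cite[Theorem 1.3.1]{BW}, due to Simpson in the projective case, says that they are finite unions of torsion translates of subtori. Hence
\[
\chi\in\chi_0\mathbb T\subset\Sigma,
\]
where $\chi_0$ has finite order $N$ and $\mathbb T$ is a subtorus of positive dimension. We may take $N>1$. Choose $\lambda\in\Lie\mathbb T\subset H^1(X,\C)$ which lies in no proper rational subspace of $\Lie\mathbb T$.

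\emph{Step 2: an auxiliary representation.} For small $t\in\C$, the local system $W\otimes\chi_0e^{t\lambda}$ has $H^0=0$ and $H^1\ne0$. Its space of cocycles thus has dimension greater than $\dim W$. Using a finite presentation of $\pi_1(X)$, the cocycles with coefficients in $\C\{t\}$ form the kernel of a map between free $\C\{t\}$-modules. This kernel is a direct summand of rank greater than $\dim W$. It therefore contains a cocycle $c$ whose value $c_0$ at $t=0$ is not a coboundary. Define
\[
\rho'=(\rho_S,\chi_0,\lambda,c\bmod t^4):\pi_1(X)\longrightarrow
G'=(S\times\mu_N\times\mathbb G_a)\ltimes\bigl(W\otimes\C[t]/(t^4)\bigr),
\]
where $a\in\mathbb G_a$ acts by $e^{at}$.

The abelianization of the unipotent radical of $G'$ is $\C\oplus W$. The two summands are simple and non isomorphic as modules over $S\times\mu_N$, and the classes of $\lambda$ and $c_0$ are nonzero. It follows that $\rho'$ is Zariski dense. Moreover
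\[
\dim G'=\dim S+1+4\dim W\le4d ,
\]
and $\rho'$ is of Hodge origin on the cover which kills $\chi_0$.

\emph{Step 3: conclusion.} By Corollary \ref{C:twostep} there is a virtual fibration, with $\dim Z\le32d^2$ and fiber $F$, such that the radical $\fn$ of $\fg'_f$ has class at most two. Note that $\fn$ is an ideal of $\fg'$ contained in the radical of $\fg'$.

Assume $\lambda|_F\ne0$. Then $\fn$ contains an element $y$ whose $\mathbb G_a$-component is $1$. It contains $[y,w]=tw$ for every $w\in W$, and $[y,[y,tw]]=t^3w$ is nonzero for $w\neq 0$. This is impossible.

So $\lambda|_F=0$. The kernel of $H^1(X,\C)\to H^1(F,\C)$ is rational, hence contains $\Lie\mathbb T$. Thus $\chi$ has finite order on $F$, and $\fg_f\ne\fg$. This contradicts primitivity.
\end{proof}

\section{Structure}\label{S:structure}

In this section, until the final proofs, $\rho$ is of Hodge origin and $2d^2$-primitive, with $\dim\fg\le d$. We let $M$ be its Hodge envelope, $U$ the unipotent radical of $M$, and $\fu=W_{-1}\fm$.

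\subsection{The Hodge types of the envelope}
Theorem \ref{T:fibration} gives information about one twist at a time, and only on the fibers of a fibration. We now combine the twists to control all of $\fm$.

\begin{prop}\label{P:types}
We have $\fb(\fm)=0$. In other words, the Hodge types of $\fm$ are among
\[
(-1,1),\ (0,0),\ (1,-1),\qquad(-1,0),\ (0,-1),\qquad(-1,-1).
\]
\end{prop}

These are the types allowed in Pink's definition of a mixed Shimura datum \cite{Pink}.

\begin{proof}
Let $\fk$ now denote any twist. By Theorem \ref{T:fibration} and Lemma \ref{L:envelope}(4), there is a virtual fibration, depending on $\fk$, with
\begin{equation}\label{E:two}
\fb(\fm_f)\subset\fk\qquad\text{and}\qquad\fm_f+\fk=\fm .
\end{equation}
Put $\fu_f=W_{-1}\fm_f$. Both $\fu$ and $\fu_f$ map onto the radical of $\fm/\fk$, so $\fu\subset\fu_f+\fk$. We shall use repeatedly that a subspace contained in every twist is zero.

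\emph{Step 1: $\fu$ has class at most two.} Indeed $[\fu,[\fu,\fu]]\subset W_{-3}\fm_f+\fk\subset\fk$ for every twist.

\emph{Step 2: the ideal $\fp$ generated by a Levi subalgebra satisfies $\fb(\fp)=0$.} Write $\fp=\sum\fp_i$, where $\fp_i$ is the ideal generated by the $i$-th simple factor. It is the smallest ideal whose image in $\mathrm{Gr}_0^W\fm$ contains that factor. It is therefore stable under every connected group of automorphisms of $\fm$, and in particular bigraded.

By the second relation in \eqref{E:two}, each $\fp_i$ is contained in $\fm_f$ or in $\fk$. By the first, $\fb(\fp_i)\subset\fk$ in both cases. As this holds for every twist, $\fb(\fp)=0$.

\emph{Step 3: $\fm^{\le-2}=[\fu^{-1},\fu^{-1}]$.} Since $F^{-1}\fm$ generates $\fm$, the abelianization of $\fm$ has nothing in degree $\le-2$. By \eqref{E:bad},
\[
\fb(\fm)\subset[\fm,\fm]=\fp+[\fu,\fu].
\]
Step 2 then gives $\fb(\fm)\subset[\fu,\fu]$. So $\fu/[\fu,\fu]$ has only the types $(-1,0)$, $(-1,-1)$ and $(0,-1)$, and lives in degrees $-1$ and $0$. By Step 1, $[\fu,\fu]$ is a quotient of $\bigwedge^2(\fu/[\fu,\fu])$. The claim follows.

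\emph{Step 4: $[\fu^{-1},\fu^{-1}]=0$.} Fix a twist $\fk$ and work modulo it. The image of $\fu$ is spanned by $\fu_f^{-1}$ and $\fu_f^{0,-1}$, because the other components of $\fu_f$ lie in $\fb(\fm_f)$. Given $y\in\fu^{-1}$, write
\[
y\equiv a+b,\qquad a\in\fu_f^{-1},\quad b\in\fu_f^{0,-1}.
\]
If $c\in\fu_f^{0,-1}$, then $[b,c]\in\fm_f^{0,-2}\subset\fk$. If $c\in\fu_f^{-1}$, then $[b,c]\equiv[y-a,c]$. The latter bracket lies in $\fm_f^{-2}\subset\fk$, since $\fm_f$ is an ideal. Hence $b$ commutes with $\fu$ modulo $\fk$.

For a second element $y'\equiv a'+b'$ of $\fu^{-1}$ we get $[y,y']\equiv[a,a']\equiv0$. This holds for every twist, so $[y,y']=0$.

Thus $\fm^{\le-2}=0$, and $\fb(\fm)=0$ by \eqref{E:bad}.
\end{proof}

\subsection{The Shimura variety and the variation of $1$-motives}

\begin{lemma}\label{L:Shimura}
After a finite \'etale cover, the monodromy in $\mathbf S=M/U$ is induced by a morphism from $X$ to a Shimura variety $\Gamma\backslash\mathcal D$ of the group $\mathbf S$.
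\end{lemma}
\begin{proof}
The Lie algebra $\mathrm{Gr}^W_0\fm$ of $\mathbf S$ is the fiber of a polarizable variation of weight zero, compatible with the bracket. Its types are among $(-1,1)$, $(0,0)$, $(1,-1)$. The polarization is invariant under $\mathbf S$, so the Weil operator is a Cartan involution. By \cite[\S1.1]{DeligneShimura}, the $\mathbf S(\R)^+$-orbit $\mathcal D$ of this Hodge structure is the symmetric space of $\mathbf S$ and is Hermitian. The variation defines an equivariant holomorphic map from the universal cover of $X$ to $\mathcal D$.

By Lemma \ref{L:envelope}(3), on a finite cover the monodromy lies in a torsion free arithmetic subgroup $\Gamma\subset\mathbf S(\R)^+$. The resulting map $X\to\Gamma\backslash\mathcal D$ is algebraic by Borel's theorem \cite{Borel}.
\end{proof}

\begin{lemma}\label{L:motive}
There is a representation of $M$, faithful on $U$, whose local system is a variation of $1$-motives.
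\end{lemma}
\begin{proof}
We may assume $\fu\ne0$. Let $\fd$ be the space of derivations $D$ of $\fm$ which preserve the weight filtration and for which there is a scalar $c$ such that $D$ acts on each $\mathrm{Gr}^W_k\fm$ as multiplication by $ck$. These derivations take values in $\fu$. The space $\fd$ is defined over $\Q$ and stable under $\mathbf H$, so it is a mixed Hodge substructure of $\End(\fm)$. It contains the derivation $w$ which acts on $\fm^{p,q}$ by $p+q$. Hence $\fd/W_{-1}\fd$ is one dimensional, of type $(0,0)$.

We claim that $W_{-1}\fd$ has no type $(p,q)$ with $\min(p,q)\le-2$. Let $D$ be a derivation of such a type. The sum $\fs=\bigoplus\fm^{r,-r}$ is a bigraded Levi subalgebra. By Whitehead's lemma, $D|_\fs$ is the bracket with an element of $\fm$, which we may take in $\fm^{p,q}$. This space is zero by Proposition \ref{P:types}, so $D|_\fs=0$. Also $D|_\fu=0$, since both indices of every type of $\fu$ are $-1$ or $0$. This proves the claim.

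The mixed Hodge structure $E=\fd\oplus\fu$ therefore has types among $(0,0)$, $(-1,0)$, $(0,-1)$, $(-1,-1)$. Let $\fm$ act on it by
\[
y\cdot(D,u)=\bigl(0,\ [y,u]+D(y)\bigr).
\]
This is an action because each $D$ is a derivation. The radical acts nilpotently, and as a module over a Levi subalgebra $E$ is the sum of $\fu$ and a trivial module. So the action integrates to a rational representation of $M$. It is faithful on $U$, because $w$ is injective on $\fu$.

The formula is $\mathbf H$-equivariant. Thus $E$ is a representation of $M\rtimes\mathbf H$, that is, a variation (Theorem \ref{T:DE}). It has an integral structure by Lemma \ref{L:envelope}(3).
\end{proof}

\subsection{Proof of Theorem \ref{THM:A}}
Write $\rho=\rho_1\cdot\tau$ as in Proposition \ref{P:torus}, and decompose $\C^n$ under the central torus. This expresses $\rho$ as a sum of subrepresentations of $\rho_1$ twisted by characters. It remains to see that $\rho_1$ is modular.

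Let $M$ be the Hodge envelope of $\rho_1$. The sum of a faithful representation of $M/U$ and of the representation of Lemma \ref{L:motive} is a faithful representation of $M$. Every representation of $M_\C$, and $\rho_1$ in particular, is a subquotient of a sum of tensor products of this representation and its dual. By Lemmas \ref{L:Shimura} and \ref{L:motive}, the two summands are local systems of kinds (b) and (c). \qed

\subsection{Proof of Corollary \ref{COR:B}}
Consider the virtual fibrations which satisfy
\[
\dim Z\le32d^2\,(d-\dim\fg_f).
\]
The map to a point is one of them. Choose one with $\dim\fg_f$ minimal. If $\rho$ were not $32d^2$-primitive on a very general fiber, Lemma \ref{L:compose} would give another one with smaller $\fg_f$. So Theorem \ref{THM:A} applies to the very general fiber. \qed

\subsection{Proof of Corollary \ref{COR:C}}
By Proposition \ref{P:torus}, $\fg$ is the direct sum of $\ft$ and of a quotient of $\fm$, where $M$ is the Hodge envelope of $\rho_1$. It suffices to check the three assertions for $\fm$.

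The variation $W_{-2}\fm$ is integral and polarizable, with the single type $(-1,-1)$. Its monodromy is therefore finite, and $W_{-2}\fm$ is central. This gives (1).

Each $\Q$-simple factor of $M/U$ contains an infinite subgroup preserving a lattice, so it is not compact over $\R$. Hence every complex simple factor is Galois conjugate to one which acts on a Hermitian symmetric domain of positive dimension. This gives (2).

Finally $\mathrm{Gr}^W_{-1}\fm$ is a polarizable variation with types $(-1,0)$ and $(0,-1)$. Assertion (3) is Satake's classification of the representations which occur in such variations, see \cite[\S1.3]{DeligneShimura}. \qed

\section{Transversely homogeneous foliations}\label{S:foliations}

\subsection{Proof of Theorem \ref{THM:D}}
Let $\mathcal F=s^*\mathcal H$ on $X$, and let $\rho:\pi_1(X)\to G$ be the monodromy of $P$. Take the virtual fibration given by Corollary \ref{COR:B}. There are three cases.

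{\bf First case: $\fg_f=0$.} By Lemma \ref{L:descent} we may assume that $\pi^*\rho$ is the pull-back of a representation of $\pi_1(Z)$. Let $P_Z$ be the corresponding flat algebraic $G$-bundle with regular singularities, and $\mathcal H_Z$ the Riccati foliation on $P_Z/H$. By the Riemann--Hilbert correspondence \cite{Deligne}, $\pi^*P$ and $f^*P_Z$ are isomorphic as flat algebraic bundles. The section $s$ becomes a morphism $\Phi:X'\to P_Z/H$, and $\pi^*\mathcal F=\Phi^*\mathcal H_Z$.

{\bf Second case: $\fg_f$ is nonzero and solvable.} By Corollary \ref{COR:C}, on a finite cover of $F$ the algebraic monodromy group is the product of a torus and of a unipotent group of class at most two. As the singularities are regular, the flat bundle reduces algebraically to this group. The reduction is trivial on a Zariski open subset, since the group is connected and solvable.

The toric part of the connection is solved by exponentials of primitives of closed forms. The unipotent part is solved by two successive quadratures. The developing map is the expression of $s$ in a horizontal frame, so it has the stated form.

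{\bf Third case: $\fg_f$ is not solvable.} The group $\mathbf S$ of Lemma \ref{L:Shimura} is then nontrivial, and the morphism to the Shimura variety is nonconstant. The description of the monodromy is the one obtained in the proof of Theorem \ref{THM:A}. \qed

\section{Examples}\label{S:examples}

The first two examples show that, for a fixed group, each of the three kinds of modular local systems occurs in representations of arbitrarily high primitivity. The third shows that the base in Corollary \ref{COR:B} has to grow with $d$.

\begin{example}
Let $A$ be a simple abelian variety of dimension $g$. Every subvariety of positive dimension generates $A$, so the first homology group of its smooth locus maps onto a subgroup of finite index of $\pi_1(A)$. Hence every representation of $\pi_1(A)$ is $(g-1)$-primitive. This applies to arbitrary characters. It also applies to homomorphisms to $\mathbb G_a$, which come from the variation of $1$-motives $[\Z\to A]$ parametrized by $A$.
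\end{example}

\begin{example}
Let $K$ be a totally real field of degree $g$. Let $J$ be the Jacobi group, the semidirect product of $\SL_2$ with the three dimensional Heisenberg group. A neat arithmetic subgroup of $J(K)$ is the fundamental group of a mixed Shimura variety $X$ \cite{Pink}. This variety is a $\mathbb G_m^g$-bundle over a family of abelian $g$-folds over a Hilbert modular variety $\mathfrak H$ of dimension $g$. An embedding of $K$ in $\C$ gives a Zariski dense representation $\pi_1(X)\to J(\C)$.

If $\dim Z<g$, the fibers of a virtual fibration map nonconstantly to $\mathfrak H$. Their monodromy in $\SL_2(K)$ is then infinite, since bounded holomorphic functions on quasiprojective manifolds are constant. An ideal of $\Lie J$ which is not contained in the radical is everything, so the representation is $(g-1)$-primitive. Thus nilpotency class two, with a nontrivial action of the semisimple part, does occur in Corollary \ref{COR:C}.
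\end{example}

\begin{example}
Let $X=C_1\times\dots\times C_k$ be a product of curves of genus two. Let $\rho$ be a product of Zariski dense representations $\pi_1(C_i)\to\SL_2(\C)$, each having a transcendental trace. Here $d=3k$. A fiber of positive dimension dominates some $C_i$. The restriction of $\rho$ to it then has a simple factor with a transcendental adjoint trace, and cannot be modular. So the base in Corollary \ref{COR:B} has dimension at least $d/3$. We do not know whether a bound linear in $d$ always holds.
\end{example}

\begin{thebibliography}{99}

\bibitem{Arapura} D. Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. \textbf{6} (1997), 563--597.

\bibitem{BT} B. Bakker and J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. \textbf{217} (2019), 77--94.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

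\bibitem{Bonnet} P. Bonnet, \emph{Minimal invariant varieties and first integrals for algebraic foliations}, Bull. Braz. Math. Soc. \textbf{37} (2006), 1--17.

\bibitem{Borel} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972), 543--560.

\bibitem{BW} N. Budur and B. Wang, \emph{Absolute sets and the Decomposition Theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 469--536.

\bibitem{CDY} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem{Campana} F. Campana, \emph{Ensembles de Green--Lazarsfeld et quotients r\'esolubles des groupes de K\"ahler}, J. Algebraic Geom. \textbf{10} (2001), 599--622.

\bibitem{CDHP} J. Cao, Y. Deng, C. D. Hacon and M. P\u aun, \emph{Two-step nilpotent monodromy of local systems on special varieties}, arXiv:2603.14539.

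\bibitem{Chiu} K. C. T. Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, arXiv:2101.10968.

\bibitem{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008), 1271--1331.

\bibitem{DE} M. D'Addezio and H. Esnault, \emph{On the universal extensions in Tannakian categories}, Int. Math. Res. Not. (2022); arXiv:2009.14170.

\bibitem{Deligne} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. \textbf{163}, Springer, 1970.

\bibitem{HodgeIII} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem{DeligneShimura} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, part 2, Amer. Math. Soc., 1979, 247--289.

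\bibitem{Delzant} T. Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. \textbf{348} (2010), 119--125.

\bibitem{GK} Z. Gao and B. Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, arXiv:2101.10938.

\bibitem{Hain} R. Hain, \emph{The Hodge de Rham theory of relative Malcev completion}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{31} (1998), 47--92.

\bibitem{JZ} J. Jost and K. Zuo, \emph{Harmonic maps into Bruhat--Tits buildings and factorizations of $p$-adically unbounded representations of $\pi_1$ of algebraic varieties I}, J. Algebraic Geom. \textbf{9} (2000), 1--42.

\bibitem{Kashiwara} M. Kashiwara, \emph{A study of variation of mixed Hodge structure}, Publ. Res. Inst. Math. Sci. \textbf{22} (1986), 991--1024.

\bibitem{Katzarkov} L. Katzarkov, \emph{Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications}, arXiv:alg-geom/9402012.

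\bibitem{LS} A. Langer and C. Simpson, \emph{Rank 3 rigid representations of projective fundamental groups}, Compos. Math. \textbf{154} (2018), 1534--1570.

\bibitem{LPT} F. Loray, J. V. Pereira and F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. \textbf{3} (2016), 263--308.

\bibitem{Mochizuki} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque \textbf{309} (2006).

\bibitem{Pink} R. Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften \textbf{209}, 1990.

\bibitem{Rogov} V. Rogov, \emph{O-minimal geometry of higher Albanese manifolds}, preprint, 2025.

\bibitem{Simpson} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem{Zuo} K. Zuo, \emph{Representations of fundamental groups of algebraic varieties}, Lecture Notes in Math. \textbf{1708}, Springer, 1999.

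\end{thebibliography}

\end{document}
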